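\documentclass{amsart}
\usepackage{amssymb}
\allowdisplaybreaks

\newtheorem*{theorem*}{Theorem}
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem*{corollary*}{Corollary}

\let\on=\operatorname
\def\Ham{\on{Ham}}
\def\Ad{\on{Ad}}
\def\ad{\on{ad}}
\def\tr{\on{tr}}
\def\Fl{\on{Fl}}
\def\CP{\mathbb{CP}}
\def\g{\mathfrak g}
\def\E{\mathbb E}
\def\sA{\mathsf A}\def\sB{\mathsf B}\def\sC{\mathsf C}
\def\sa{\mathsf a}\def\sbb{\mathsf b}\def\scc{\mathsf c}

\begin{document}
\title[Property (T) for Hamiltonian diffeomorphisms]
{Kazhdan's property (T) for the Hamiltonian group of complex projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Property (T); Hamiltonian Diffeomorphisms; Unitary Representations; Bochner Method; Spectral Gap}
\subjclass[2020]{Primary 22D55, 58D05; Secondary 22E66, 53D22}

\begin{abstract}
For $n\ge3$ the group of Hamiltonian diffeomorphisms of $\CP^n$, with the $C^\infty$-topology, has Kazhdan's property (T). For $n=1$ it does not.
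\end{abstract}

\maketitle

\subsection*{Introduction}
A topological group $G$ has property (T) if there are a compact set $Q\subset G$ and $\varepsilon>0$ with the following property: a continuous unitary representation $\pi$ has a non-zero invariant vector as soon as some unit vector $v$ satisfies $\|\pi(g)v-v\|\le\varepsilon$ for all $g\in Q$; see \cite{Kaz,BHV}. Examples which are not locally compact include the loop groups of $SL_k(\mathbb C)$ for $k\ge3$ \cite{Sha}, the unitary group of a Hilbert space \cite{Bek}, oligomorphic groups \cite{ET}, and all Roelcke precompact Polish groups \cite{Iba}. See \cite{Pes} for a survey.

The theorem of \cite{Iba} covers the group of all measure preserving transformations of a probability space. We consider the corresponding question for the symmetry group of classical mechanics: can the group of Hamiltonian diffeomorphisms of a closed symplectic manifold have property (T)? We know of no earlier example. These groups are not Roelcke precompact, since $g\mapsto\log\sup|Tg|$ is continuous, subadditive and unbounded. Our main theorem is a spectral gap for all unitary representations at once, and it has the following consequence.

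\begin{theorem*}
Let $n\ge3$. Then the group $\Ham(\CP^n)$ of Hamiltonian diffeomorphisms for the Fubini--Study form, with the $C^\infty$-topology, has property {\rm(T)}.
\end{theorem*}

In the last section we show that this fails for $n=1$. Our argument does not decide the case $n=2$.

The proof carries the Bochner method over to the infinite-dimensional space $\Ham(\CP^n)/PU(n+1)$. For symmetric spaces this method is due to \cite{Mat} and \cite{MSY}; for its relation to property (T) see \cite{FH}. We aim at an inequality $\Delta^2\ge\lambda\Delta$ certified by a sum of squares, as is done for discrete groups in \cite{Oza,KKN}. We also need smooth vectors. These can be absent for infinite-dimensional Lie groups \cite{BN}; for certain representations of full diffeomorphism groups they were constructed in \cite{Shi}. We include a construction for the Hamiltonian group.

\subsection*{The group of Hamiltonian diffeomorphisms}
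Put $N=n+1$, $E=\mathbb C^N$, $M=\CP^n$, $G=\Ham(M)$ and $K=PU(N)\subset G$. Since $M$ is simply connected, $G$ is the identity component of the symplectomorphism group, and it is closed in $\on{Diff}(M)$. Its Lie algebra $\g$ consists of the smooth real functions with mean zero. We write $\exp f$ for the time one map of the Hamiltonian vector field of $f$. These maps generate a dense subgroup, as one sees by approximating a time dependent Hamiltonian by one which is piecewise constant in time. We have $\Ad(g)u=u\circ g^{-1}$, and we choose the sign of the Poisson bracket so that $\{f,u\}=\ad(f)u$. The $L^2$-product $(\ ,\ )$ on $\g$ is $\Ad$-invariant. Let $L$ be the identity plus the non-negative Laplacian of $M$, and let $\|u\|_s=(L^su,u)^{1/2}$.

Under $K$ the space $\g$ is the closure of $\bigoplus_{l\ge1}V_l$. Here the complexification of $V_l$ is the space of traceless tensors in $S^lE\otimes S^lE^*$, viewed as polynomials of bidegree $(l,l)$ on the unit sphere. These modules are irreducible and pairwise non-isomorphic, and $V_1$ is the Lie algebra of $K$. For $N\ge3$ the bracket of $z_1^2\bar z_2\bar z_N$ with $z_1^{l-1}z_2\bar z_N^l$ is a non-zero multiple of $(z_1\bar z_N)^{l+1}$. Thus $V_1$ and $V_2$ generate a dense subalgebra of $\g$. We put $V=V_2$ and fix an orthonormal basis $(e_i)$ of $V$.

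Let $f_1,f_2,\dots$ be independent copies of $\sum_i\pm e_i$, with independent fair signs. For $0<\tau\le1$ consider the random walk $\gamma_m=\exp(\sqrt{2\tau}f_1)\cdots\exp(\sqrt{2\tau}f_m)$. For each $s\in\mathbb N$ it satisfies
\begin{equation}
\E\,\|\Ad(\gamma_m^{-1})u\|_s^4\le e^{C_sm\tau}\|u\|_s^4 .\tag{$*$}
\end{equation}
Indeed, for $f=\sum\pm e_i$ let $y(t)=\|\Ad(\exp tf)u\|_s^2$. The operator $\ad f$ is skew, and $[L^s,\ad f]$ and $[[L^s,\ad f],\ad f]$ have order at most $2s$. Hence $|y'|+|y''|\le Cy$, and so $\frac12(y(t)^2+y(-t)^2)\le(1+Ct^2)y(0)^2$ for $|t|\le2$. Now iterate.

\subsection*{The Laplacian of a unitary representation}
Let $\pi$ be a strongly continuous unitary representation of $G$ on $H$, and let $X_f$ be the skew-adjoint generator of $\pi(\exp tf)$. We call $v\in H$ \emph{smooth} if, for every $r$, the expression $X_{f_1}\cdots X_{f_r}v$ is defined on all of $\g^r$, and is multilinear and continuous there. The space $H^\infty$ of smooth vectors is preserved by $G$, by each $X_f$, and by averaging over $K$. On $H^\infty$ we define
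$$
\Delta=-\sum_iX_{e_i}^2 .
$$
This operator is symmetric and non-negative, and it commutes with $K$.

\begin{maintheorem*}
For each $n\ge3$ there is $\lambda>0$ such that the following holds. In every continuous unitary representation of $\Ham(\CP^n)$ the space $H^\infty$ is dense and $\Delta$ is essentially self-adjoint. If there is no non-zero invariant vector, then
$$
\langle\Delta v,v\rangle\ge\lambda\|v\|^2\qquad\text{for all $K$-invariant }v\in H^\infty .
$$
\end{maintheorem*}

Let us deduce property (T). Choose $\varepsilon>0$ with $4\varepsilon<1-e^{-\lambda}$, and take $\tau=1/m$. Apply $(*)$ to a basis of $V_1$, which embeds $M$ into Euclidean space. By Chebyshev's inequality there is a set $Q\subset G$, closed and bounded in every $C^s$-norm, which for each $m$ contains $\gamma_m$ with probability at least $1-\varepsilon$. Since its elements preserve volume, $Q$ is compact. We add $K$ to $Q$.

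Suppose that $\pi$ has no non-zero invariant vector, and that $Q$ moves a unit vector $v$ by at most $\varepsilon$. The contractions $F_\tau=\E\,\pi(\gamma_1)$ have derivative $-\Delta$ at $\tau=0$ on the core $H^\infty$. By Chernoff's product formula \cite{Che}, $\E\,\pi(\gamma_m)=F_{1/m}^m$ converges strongly to $e^{-\bar\Delta}$. Hence $\|e^{-\bar\Delta}v\|\ge1-3\varepsilon$. But $v$ is within $\varepsilon$ of its average over $K$, so the Main Theorem gives $\|e^{-\bar\Delta}v\|\le e^{-\lambda}+\varepsilon$. This is a contradiction.

\subsection*{Relations to affine actions and to stochastic flows}
The group $\Ham(\CP^n)$ carries an unbounded quasimorphism and has infinite diameter in Hofer's metric \cite{EP}. The first part of the next statement shows that its isometric actions on Hilbert spaces are nevertheless bounded. The second part concerns the stochastic flow driven by the finitely many Hamiltonians in a basis of $V_1\oplus V_2$. The motion of $k$ points under this flow has a spectral gap which is uniform in $k$.

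\begin{corollary*}
Let $n\ge3$.

{\rm(a)} Every continuous action of $\Ham(\CP^n)$ by affine isometries on a real Hilbert space has a fixed point.

{\rm(b)} Let $\zeta_1,\dots,\zeta_d$ be the Hamiltonian vector fields of an orthonormal basis of $V_1\oplus V_2$, acting diagonally on $M^k$. There is a constant $C$, depending only on $n$, such that for all $k\ge1$ and all $u\in C^\infty(M^k)$ with mean zero
$$
\int_{M^k}|u|^2\le C\sum_{i=1}^d\int_{M^k}|\zeta_iu|^2 .
$$
\end{corollary*}

Part (a) holds for every topological group with property (T), by Delorme's theorem \cite[Theorem 2.12.4]{BHV}. For (b), note that Hamiltonian vector fields span the tangent spaces of the connected manifold of $k$ distinct points. So only the constants in $L^2(M^k)$ are invariant. Apply the Main Theorem to the $K$-average of $u$, and use the least non-zero eigenvalue of the Casimir element of $K$ for the remainder.

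\subsection*{Proof of the Main Theorem}
Steps (1) and (2) are analytic. The rest of the proof is a computation with $K$-invariant forms on $V$.

\medskip\noindent(1) \emph{The space $H^\infty$ is dense in $H$.}

Let $v_0\in H$ and $\delta>0$. For some $k\ge1$ there is a $C^k$-neighborhood of the identity which moves $v_0$ by at most $\delta$. Let $S$ be the intersection of the weak closures of $\pi(U)$, over all $C^k$-neighborhoods $U$ of the identity. This is a semigroup of contractions. It therefore fixes the vector $v$ of least norm in the closed convex hull of $Sv_0$, and $\|v-v_0\|\le\delta$. If $g\to1$ in $C^k$, all weak cluster points of $\pi(g)$ lie in $S$. Thus $\pi(g)v\to v$ weakly, and hence in norm. It suffices to approximate this vector $v$. We use an infinite product of G\aa rding averages.

For $j\ge1$ let $W_j\subset\g$ be spanned by the eigenfunctions of $L$ with eigenvalue at most $4^j$, and let $\Pi_j$ be the orthogonal projection onto $W_j$. For $0<\varepsilon\le1$ let $B_j\subset W_j$ be the $L^2$-ball of radius $\varepsilon2^{-(k+2n+3)j}$. By Sobolev's inequality,
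$$
\|h\|_{C^{m+1}}\le C_m\varepsilon\,2^{(m-k-2)j}\qquad(h\in B_j,\ m\ge0).
$$
So for $h_i\in B_i$ the products $g_j(h)=\exp h_1\cdots\exp h_j$ are $C^k$-close to the identity, uniformly in $j$ and $h$. Fix $\varepsilon$ so that they move $v$ by at most $\delta$.

Given $f\in\g$, define $r_1=f$ and $r_{j+1}=R_j(h_j)r_j$, where
\begin{align*}
R_j(h)&=\Ad(\exp(-h))-\int_0^1\Ad(\exp(-th))\,dt\;\Pi_j\\
&=\Ad(\exp(-h))(1-\Pi_j)-\int_0^1t\Ad(\exp(-th))\,dt\,\ad(h)\Pi_j .
\end{align*}
Since $r_i$ depends only on $h_1,\dots,h_{i-1}$, the formula $Z_f=(\Pi_1r_1,\Pi_2r_2,\dots)$ defines a divergence free vector field on each $B_1\times\dots\times B_j$. The formula for the derivative of $\exp$ gives, by induction on $j$,
\begin{equation}
g_j^{-1}\,Z_fg_j=\Ad(g_j^{-1})f-r_{j+1},\tag{$**$}
\end{equation}
where the left side is the left logarithmic derivative of $g_j$ along $Z_f$.

For even $s\ge2$ put $|u|_{j,s}=\max(\|u\|_s,2^{(j-1)s}\|u\|_0)$. By interpolation, $\|u\|_\sigma\le2^{-(j-1)(s-\sigma)}|u|_{j,s}$ for $0\le\sigma\le s$. For $h\in B_j$ and $u_t=\Ad(\exp th)u$, the norm $\|u_t\|_0$ is constant and
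$$
\Big|\frac d{dt}\|u_t\|_s\Big|\le\|[L^{s/2},\ad h]u_t\|_0\le C\sum_{m=1}^s\|h\|_{C^{m+1}}\|u_t\|_{s+1-m}\le C2^{-j}|u_t|_{j+1,s}.
$$
So $\Ad(\exp th)$ has norm at most $1+C2^{-j}$ for $|\cdot|_{j+1,s}$, if $|t|\le1$. As maps from $|\cdot|_{j,s}$ to $|\cdot|_{j+1,s}$, the operator $1-\Pi_j$ has norm at most $1$, and $\ad(h)\Pi_j$ has norm at most $C2^{-j}$. Hence $R_j(h)$ has norm at most $1+C_s2^{-j}$ between these norms, and $|r_j|_{j,s}\le C_s\|f\|_s$ for all $j$ and $s$. Thus $r_j$ is \emph{rapidly decreasing}: each of its Sobolev norms decays faster than any power of $2^{-j}$, uniformly in $h$.

The same holds for $r_j'=Z_{f_1}\cdots Z_{f_m}r_j$, by induction on $m$. Indeed, $r'_{j+1}=R_jr'_j+u_j$, where $u_j$ is a finite sum of derivatives of $R_j$, applied to sequences of the same kind with fewer than $m$ factors $Z$. By Duhamel's formula, each derivative of $R_j$ loses only finitely many Sobolev orders and a power of $2^j$. So $u_j$ is rapidly decreasing, $\sum_j|u_j|_{j+1,s}$ converges, and $|r'_j|_{j,s}$ is bounded for each $s$. All these bounds are constants times products of Sobolev norms of $f,f_1,\dots,f_m$.

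Let $\varphi_i$ be a probability density on $W_i$ which, in orthonormal coordinates, is a product of copies of one bump function, rescaled to the cube inscribed in $\frac12B_i$. Let $\Phi_j=\varphi_1\otimes\dots\otimes\varphi_j$. The dimension of $W_i$ is at most a power of $2^i$, and so is the cost in $L^1$-norm of a partial derivative of $\Phi_j$ along $W_i$. The chain rule and the rapid decrease now give
$$
\|Z_{f_1}\cdots Z_{f_r}\Phi_j\|_{L^1}\le C\|f_1\|_s\cdots\|f_r\|_s,
$$
with $C$ and $s$ depending on $r$ but not on $j$. Put $v_j(\psi)=\int\psi(h)\pi(g_j(h))v\,dh$. Taking weak limits along a fixed free ultrafilter, define
$$
w(f_1,\dots,f_r)=(-1)^r\lim_jv_j(Z_{f_1}\cdots Z_{f_r}\Phi_j).
$$
These maps are multilinear and continuous. For $r=0$ we get a vector $w$ with $\|w-v\|\le\delta$.

There is $t_0>0$, independent of $j$, such that the flow $\Fl_t$ of $Z_f$ maps $\prod_{i\le j}\frac12B_i$ into $\prod_{i\le j}B_i$ for $|t|\le t_0$. By $(**)$ we have $g_j(\Fl_th)=\exp(tf)g_j(h)\rho_t$, where $\rho_0=1$ and $\rho_t$ has left logarithmic derivative $-r_{j+1}(\Fl_th)$. So $\rho_t\to1$ in $C^k$ as $j\to\infty$, uniformly in $h$ and $t$. Since $\Fl_t$ preserves volume, for $\psi$ supported in $\prod\frac12B_i$ we obtain
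$$
\|v_j(\psi\circ\Fl_{-t})-\pi(\exp tf)v_j(\psi)\|\le o(1)\|\psi\|_{L^1}\qquad(j\to\infty).
$$
Apply this to both sides of $\psi\circ\Fl_{-t}-\psi=-\int_0^t(Z_f\psi)\circ\Fl_{-t'}dt'$, with $\psi=Z_{f_1}\cdots Z_{f_r}\Phi_j$. In the limit,
$$
(\pi(\exp tf)-1)\,w(f_1,\dots,f_r)=\int_0^t\pi(\exp t'f)\,w(f,f_1,\dots,f_r)\,dt' .
$$
Hence $w(f_1,\dots,f_r)=X_{f_1}\cdots X_{f_r}w$. So $w$ is smooth, which proves (1).

For smooth $u,w$ we may now differentiate the identity
$$
\langle\pi(\exp tf)X_gu,w\rangle=-\langle\pi(\exp tf)u,X_{\Ad(\exp tf)g}w\rangle
$$
at $t=0$. By density this gives $[X_f,X_g]=X_{\{f,g\}}$ on $H^\infty$.

\medskip\noindent(2) \emph{The operator $\Delta$ is essentially self-adjoint, and every $K$-invariant vector in $\ker\bar\Delta$ is $G$-invariant.}

Let $u\in H^\infty$, $t>0$ and $u_m=F_\tau^mu=\E\,\pi(\gamma_m)u\in H^\infty$. For some $s$ we have $\|X_f^4\pi(\gamma_m)u\|\le C\|\Ad(\gamma_m^{-1})f\|_s^4$. So $(*)$ and Taylor's formula give
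$$
u_{m+1}=u_m-\tau\Delta u_m+O(\tau^2),\qquad\text{uniformly for }m\tau\le t .
$$
If $\Delta^*w=-w$, then $\langle u_{m+1},w\rangle=(1+\tau)\langle u_m,w\rangle+O(\tau^2)$. Letting $\tau\to0$ we get $e^t|\langle u,w\rangle|\le\|u\|\|w\|$ for all $t$. Thus $w=0$, which proves the first claim.

If $\bar\Delta v=0$, choose smooth $v_j\to v$ with $\Delta v_j\to0$. Then $X_{e_i}v_j\to0$. The set of all $f$ with $v\perp X_fH^\infty$ is a closed subalgebra of $\g$. It contains $V_2$, and it contains $V_1$ if $v$ is $K$-invariant. So it equals $\g$, and $v$ is fixed by every $\exp f$, hence by $G$.

\medskip
We now fix a $K$-invariant $v\in H^\infty$, and write $\langle\ ,\ \rangle$ for the real part of the inner product. The form $q(f,g)=\langle X_fv,X_gv\rangle$ on $\g$ is $K$-invariant. Therefore $q(f,g)=\sum_l\beta_l(f_l,g_l)$, where $f_l$ is the component of $f$ in $V_l$, all $\beta_l\ge0$, and $\beta_1=0$. For $f,g,f_i\in V$ put
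$$
\alpha(f,g)=\tfrac12(X_fX_g+X_gX_f)v,\qquad T(f_1,f_2,f_3,f_4)=\langle\alpha(f_1,f_2),\alpha(f_3,f_4)\rangle .
$$
Let $\mathcal S$ be the space of $K$-invariant quadratic forms on $S^2V$. We also view them as $4$-linear forms on $V$, invariant under the dihedral group generated by $(12)$ and $(13)(24)$. Then $T\in\mathcal S$ is positive semidefinite, and its value on $\iota=\sum_ie_i\otimes e_i$ is $\|\Delta v\|^2$. For $F\in\mathcal S$ let
$$
\kappa_F(f,g)=F(f,f,g,g)-F(f,g,f,g).
$$
By polarization, $\kappa_F=0$ if and only if $F$ is symmetric in all four arguments.

\medskip\noindent(3) \emph{For $f,g\in V$ we have $\kappa_T(f,g)=\sum_{l=1}^3(\beta_2-\frac34\beta_l)\|\{f,g\}_l\|_0^2$.}

This is the Gauss equation for the orbit of $v$, combined with Arnold's curvature formula \cite{Arn}. We check it directly. The bracket $h=\{f,g\}$ has bidegree $(3,3)$, so it lies in $V_1\oplus V_2\oplus V_3$. Write $X,Y,Z$ for $X_f,X_g,X_h$. Then
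$$
\langle X^2v,Y^2v\rangle=\langle YXv,XYv\rangle-\langle Xv,ZYv\rangle=\|\alpha(f,g)\|^2-\tfrac14q(h,h)-\langle Xv,ZYv\rangle .
$$
Expanding the three commutators, and then using the invariance of $(\ ,\ )$, we find
$$
2\langle Xv,ZYv\rangle=q(h,\{f,g\})+q(g,\{f,h\})+q(f,\{h,g\})=q(h,h)-2\beta_2\|h\|_0^2 .
$$
This proves (3).

\medskip
The only negative term in (3) is the one with $\beta_3$. To control it we need coordinates on $\mathcal S$. By the first fundamental theorem of invariant theory \cite{Wey}, the invariant $4$-linear forms on $V^{\mathbb C}$ are spanned by complete contractions. Evaluate them on
$$
f_i=u_i^2\otimes\theta_i^2,\qquad u_i\in E,\quad\theta_i\in E^*,\quad\theta_i(u_i)=0 .
$$
They become the monomials in $x_{ij}=\theta_j(u_i)$, $i\ne j$, which have degree $2$ in each row and each column. As $N\ge4$, the $x_{ij}$ are independent variables, so distinct monomials give linearly independent forms. Each monomial is a product of two of the nine monomials $\prod_ix_{i\sigma(i)}$, where $\sigma$ is a permutation without fixed points. We denote these nine by
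\begin{gather*}
\sA=(12)(34),\quad\sB=(13)(24),\quad\sC=(14)(23),\\
\sa=(1324),\quad\sbb=(1234),\quad\scc=(1243),
\end{gather*}
and by $\sa',\sbb',\scc'$ for the inverse cycles. The only coincidences among the products are $\sa\sa'=\sB\sC$, $\sbb\sbb'=\sA\sC$ and $\scc\scc'=\sA\sB$. The resulting $42$ monomials fall into $13$ dihedral orbits, whose averages $[\ \cdot\ ]$ form a basis of $\mathcal S$. We define a linear functional $\Lambda$ on $\mathcal S$ by
\begin{gather*}
\Lambda[\sA^2]=12(N+1),\qquad\Lambda[\sB^2]=-6(N+1),\qquad\Lambda[\sA\sB]=-2,\qquad\Lambda[\sB\sC]=4,\\
\Lambda[\sA\sa]=2,\qquad\Lambda[\sB\sbb]=-1,\qquad\Lambda[\sA\sbb]=6,\qquad\Lambda[\sB\sa]=\Lambda[\sB\scc]=-3,\\
\Lambda[\sa^2]=\Lambda[\sbb^2]=\Lambda[\sa\sbb]=\Lambda[\sbb\scc]=0 .
\end{gather*}
The totally symmetric forms are spanned by
\begin{gather*}
[\sA^2]+2[\sB^2],\qquad2[\sA\sB]+[\sB\sC],\qquad[\sA\sa]+2[\sB\sbb],\\
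[\sA\sbb]+[\sB\sa]+[\sB\scc],\qquad[\sa^2]+2[\sbb^2],\qquad2[\sa\sbb]+[\sbb\scc],
\end{gather*}
and $\Lambda$ vanishes on all of them. Thus $\Lambda(F)$ depends only on $\kappa_F$.

\medskip\noindent(4) \emph{We have $\Lambda(T)=-c\,(\beta_2-\frac34\beta_3)$, where $c>0$ depends only on $n$.}

Contract an upper index of $f_1$ with a lower index of $f_2$, and symmetrize the result to a tensor $Y_{12}\in S^3E\otimes S^3E^*$. Up to a constant factor, $\{f_1,f_2\}$ is the polynomial given by $Y=Y_{12}-Y_{21}$. For $k=0,1,2$, the number $|\tr^kY|^2$ is a combination with positive coefficients of the $\|\{f_1,f_2\}_l\|_0^2$ with $l\le3-k$. This system is triangular, so (3) reads
$$
\kappa_T(f_1,f_2)=c_0(\beta_2-\tfrac34\beta_3)|Y|^2+c_1|\tr Y|^2+c_2|\tr^2Y|^2,
$$
where $c_0>0$ depends only on $n$, and $c_1,c_2$ are real numbers. On the tensors $f_i=u_i^2\otimes\theta_i^2$ we have
$$
Y_{12}=x_{12}\,u_1u_2^2\otimes\theta_1^2\theta_2,\qquad9\tr Y=x_{12}^2\,u_2^2\otimes\theta_1^2-x_{21}^2\,u_1^2\otimes\theta_2^2 .
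$$
For real arguments the adjoint of $Y_{34}$ is $Y_{43}$. The complete contraction of $Y_{12}$ with $Y_{43}$ is
$$
\tfrac19\,\scc\,(x_{13}x_{24}+2x_{14}x_{23})(x_{31}x_{42}+2x_{32}x_{41})=\tfrac19\,\scc\,(\sB+2\sa+2\sa'+4\sC).
$$
So $9|Y|^2$, $81|\tr Y|^2$ and $81|\tr^2Y|^2$ are the values at $(f_1,f_2,f_1,f_2)$ of
\begin{align*}
E_0&=(\scc+\scc')(\sB+2\sa+2\sa'+4\sC)-(\sbb+\sbb')(\sC+2\sa+2\sa'+4\sB),\\
E_1&=\scc^2+\scc'^2-\sbb^2-\sbb'^2,\qquad E_2=\sA(\scc+\scc'-\sbb-\sbb').
\end{align*}
These are symmetric bilinear forms on $\bigwedge^2V$. The form
$$
\hat E_k(f_1,f_2,f_3,f_4)=E_k(f_1,f_3,f_2,f_4)+E_k(f_1,f_4,f_2,f_3)
$$
lies in $\mathcal S$ and has $\kappa_{\hat E_k}(f,g)=3E_k(f,g,f,g)$. The transposition $(23)$ fixes $\sC$ and exchanges $(\sA,\sa,\sa',\scc)$ with $(\sB,\sbb,\sbb',\scc')$. Hence
\begin{gather*}
\hat E_0=4\big([\sA\sbb]-[\sB\sa]+4[\sbb\scc]-4[\sa\sbb]+4[\sB\sbb]-4[\sA\sa]\big),\\
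\hat E_1=4\big([\sbb^2]-[\sa^2]\big),\qquad\hat E_2=4\big([\sB\scc]-[\sB\sa]\big).
\end{gather*}
So $\Lambda(\hat E_0)=-12$ and $\Lambda(\hat E_1)=\Lambda(\hat E_2)=0$, and (4) follows.

\medskip\noindent(5) \emph{There is a constant $C$ such that $\Lambda(F)\le C\,F(\iota)$ for every positive semidefinite $F\in\mathcal S$.}

We write $\xi\in S^2V$ as a tensor $\xi^{ij|kl}_{pq|rs}$, where the bar separates the two factors. With summation over $x$, put
$$
\eta^{j|kl}_{pq|s}=\xi^{xj|kl}_{pq|xs},\qquad I^{kl}_{pq}=\eta^{x|kl}_{pq|x},\qquad J^{jl}_{sq}=\eta^{j|xl}_{xq|s},\qquad D=\tr I .
$$
Every trace of $\xi$ or of $\eta$ is zero or one of these. The tensor $J$ is the sum of $J^+\in S^2E\otimes S^2E^*$ and $J^-\in\bigwedge^2E\otimes\bigwedge^2E^*$, and $\tr J^\pm=D/2$.

Let $(P\eta)^{j|kl}=\frac12(\eta^{k|jl}+\eta^{l|jk})$. Let $P_1$ average the four exchanges of one upper index of $\xi$ across the bar, and let $P_2$ exchange both. The same operations on the lower indices are $\bar P,\bar P_1,\bar P_2$, and $\bar P_2\xi=P_2\xi$. On the symmetry types $3$ and $21$, the operator $P$ has the eigenvalues $1$ and $-\frac12$. On the types $4$, $31$, $22$, the operator $P_1$ has the eigenvalues $1,0,-\frac12$, and $P_2$ has $1,-1,1$. Since traces inside one factor vanish, the definitions give
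\begin{gather*}
\eta(P_2\xi)=0,\qquad\eta(P_1\xi)=\tfrac12P\eta,\qquad\eta(P_1\bar P_1\xi)=\tfrac12P\bar P\eta,\\
I(P\eta)=0,\quad J(P\eta)=\tfrac12(J^+-J^-),\quad I(P\bar P\eta)=J^+,\quad J(P\bar P\eta)=\tfrac14(I+J).
\end{gather*}

On $E^{\otimes k}\otimes E^{*\otimes k}$ let $\Gamma=\sum\tr_{ab}^*\tr_{ab}$, summed over all $k^2$ contractions. If a form $F$ is written as an inner product $\langle U,U'\rangle$ of tensors, we put $F^\sharp=\langle U,\Gamma U'\rangle$. The second column of the following table is read off from $f_i=u_i^2\otimes\theta_i^2$, and the last one from the identities above.
$$
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c|c}
F&\text{in the basis}&\Lambda(F)&F^\sharp\\\hline
(\tr D)^2&[\sA^2]&12(N+1)&0\\
|D|^2&[\sA\sbb]&6&(\tr D)^2\\
|I|^2&[\sbb^2]&0&4|D|^2\\
\langle I,J^+\rangle&[\sbb\scc]&0&2|D|^2\\
|J^+|^2&\frac12([\sA\sB]+[\sA\sa])&0&|D|^2\\
|J^-|^2&\frac12([\sA\sB]-[\sA\sa])&-2&|D|^2\\
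|\eta|^2&[\sB\scc]&-3&|I|^2+4|J^+|^2+4|J^-|^2\\
\langle\eta,P\eta\rangle&[\sa\sbb]&0&2|J^+|^2-2|J^-|^2\\
\langle\eta,P\bar P\eta\rangle&[\sB\sbb]&-1&2\langle I,J^+\rangle+|J^+|^2+|J^-|^2\\
|\xi|^2&[\sB^2]&-6(N+1)&8|\eta|^2\\
\langle\xi,P_2\xi\rangle&[\sa^2]&0&0\\
\langle\xi,P_1\xi\rangle&[\sB\sa]&-3&4\langle\eta,P\eta\rangle\\
\langle\xi,P_1\bar P_1\xi\rangle&[\sB\sC]&4&4\langle\eta,P\bar P\eta\rangle
\end{array}
$$
As $\xi$ is real, $\langle\eta,\bar P\eta\rangle=\langle\eta,P\eta\rangle$ and $\langle\xi,\bar P_1\xi\rangle=\langle\xi,P_1\xi\rangle$.

Let $F_{\mu,\nu}$ be the squared norm of the part of $\eta$ or $\xi$ with upper symmetry type $\mu$ and lower symmetry type $\nu$; it equals $F_{\nu,\mu}$. After rescaling by positive constants, the eigenvalues above give the complete list
\begin{align*}
F_{3,3}&=\langle\eta,(1+4P+4P\bar P)\eta\rangle,&F_{3,3}^\sharp&=|I+4J^+|^2,\\
F_{3,21}&=\langle\eta,(1+P-2P\bar P)\eta\rangle,&F_{3,21}^\sharp&=|I-2J^+|^2,\\
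F_{21,21}&=\langle\eta,(1-2P+P\bar P)\eta\rangle,&F_{21,21}^\sharp&=|I+J^+|^2+9|J^-|^2,\\
F_{4,4}&=\langle\xi,(1+P_2+8P_1+8P_1\bar P_1)\xi\rangle,&F_{4,4}^\sharp&=8F_{3,3},\\
F_{4,22}&=\langle\xi,(1+P_2+2P_1-4P_1\bar P_1)\xi\rangle,&F_{4,22}^\sharp&=8F_{3,21},\\
F_{22,22}&=\langle\xi,(1+P_2-4P_1+2P_1\bar P_1)\xi\rangle,&F_{22,22}^\sharp&=8F_{21,21},\\
F_{31,31}&=\langle\xi,(1-P_2)\xi\rangle,&F_{31,31}^\sharp&=\tfrac89(F_{3,3}+4F_{3,21}+4F_{21,21}).
\end{align*}

The traceless tensors of type $(\mu,\nu)$ form an irreducible $U(N)$-module whenever $\mu$ and $\nu$ together have at most $N$ rows, and different types give non-isomorphic modules; see \cite{Koi}. This applies to all our types, since $N\ge4$. Now $\xi$ is determined by $\tr D$ and the traceless parts of $D,I,J^+,J^-,\eta,\xi$. These embed $S^2V^{\mathbb C}$ into a sum of irreducible modules, in which only the type $(2,2)$ occurs twice. By Schur's lemma, a positive semidefinite $F\in\mathcal S$ is therefore a non-negative combination of $(\tr D)^2$ and of the \emph{traceless parts} of the forms
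$$
|D|^2,\qquad|xI+yJ^+|^2\quad(x,y\in\mathbb R),\qquad|J^-|^2,\qquad F_{\mu,\nu}.
$$
Here the traceless part of a form $|U|^2$ means the squared norm of the traceless part of $U$. Real $x,y$ suffice because $I$ and $J^+$ are Hermitian. All traceless parts vanish on $\iota$, while $\tr D(\iota)>0$. So (5) will follow once we show that $\Lambda\le0$ on each traceless part.

Each $F\in\mathcal S$ is the sum of its restrictions $F^W$ to the isotypic components $W$ of $S^2V$; here we do not distinguish $(\mu,\nu)$ from $(\nu,\mu)$. Let $c(\mu)$ be the sum of the contents of the boxes of $\mu$. For $\mu=1,2,11,3,21,4,31,22$ it equals $0,1,-1,3,0,6,2,0$. The Casimir element of $\mathfrak{gl}(N)$ acts on tensors of type $(\mu,\nu)$ in $E^{\otimes k}\otimes E^{*\otimes k}$ as $2(kN+c(\mu)+c(\nu)-\Gamma)$, and $\Gamma$ kills exactly the traceless ones. So on a constituent $W=(\mu',\nu')$ with $l<k$ boxes in each diagram, $\Gamma$ is the positive scalar
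$$
\gamma_W=(k-l)N+c(\mu)+c(\nu)-c(\mu')-c(\nu').
$$
Thus for the squared norm $F$ of a tensor of type $(\mu,\nu)$ we have $F^W=(F^\sharp)^W/\gamma_W$ for each such $W$, and the traceless part is what remains of $F$. This determines the numbers $\Lambda(F^W)$ row by row. We abbreviate
$$
\sigma=(x+y/2)^2,\qquad\delta=2-\frac{12}{(N-1)(N-2)}=\frac{2(N-4)(N+1)}{(N-1)(N-2)} .
$$
In each row of the next table, the last entry belongs to the traceless part.
$$
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|ccccc}
F&W\text{ trivial}&(1,1)&(2,2)&(11,11)&3\text{ boxes}\\\hline
|D|^2&\frac{12(N+1)}N&-\frac{6(N+2)}N\\
|xI+yJ^+|^2&\frac{24\sigma}N&-\frac{24\sigma}N&0\\
|J^-|^2&\frac{6(N+1)}{N(N-1)}&-\frac{6(N+2)}{N(N-2)}&0&-\delta\\
F_{3,3}&\frac{72}{N(N+2)}&-\frac{108}{N(N+3)}&0&0&-7+\frac{36}{(N+2)(N+3)}\\
F_{3,21}&0&0&0&0&-1\\
F_{21,21}&\frac{36}{N(N-1)}&-\frac{54}{N(N-2)}&0&-\frac{9\delta}{N+2}&-4+\frac9N+\frac9{N+2}
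\end{array}
$$
The row sums are $\Lambda(F)=6,0,-2,-7,-1,-4$. For $N\ge4$ every entry with non-trivial $W$ is non-positive.

It remains to treat four boxes. On $F_{4,4}$, $F_{4,22}$, $F_{31,31}$, $F_{22,22}$ the functional $\Lambda$ takes the values $2-6N$, $-28-6N$, $-6-6N$, $14-6N$. The negative entries in the last three rows of the table sum to at least $-10$, $-1$ and $-7$, respectively. For the types $(4,4)$, $(4,22)$, $(31,31)$ the relevant $\gamma_W$ are at least $N+6$, $N+3$, $N-2$. So on these three traceless parts $\Lambda$ is at most
$$
2-6N+\frac{80}{N+6},\qquad-28-6N+\frac8{N+3},\qquad-6-6N+\frac{112}{3(N-2)} .
$$
For the type $(22,22)$ we divide the entries of the last row by $\gamma_W=4N$, $3N$, $2N-2$, $2N+2$, $N$. The quotients sum to $9/N^2-4/N$, so the value of $\Lambda$ on the traceless part is
$$
14-6N+\frac{32}N-\frac{72}{N^2}.
$$
All four numbers are negative for $N\ge4$. This proves (5).

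\medskip
We can now conclude. By (4), and by (5) applied to $T$,
$$
\beta_2-\tfrac34\beta_3\ge-C\|\Delta v\|^2,
$$
with $C$ depending only on $n$. Let $m_l=\sum_{i,j}\|\{e_i,e_j\}_l\|_0^2$. We have $m_1>0$, because $(\{e_i,e_j\},u)=(e_j,\{u,e_i\})$ and $V_1$ acts non-trivially on $V$. Summing (3) over all pairs $(e_i,e_j)$ gives
\begin{align*}
\|\Delta v\|^2&=\sum_{i,j}\|\alpha(e_i,e_j)\|^2+(m_1+\tfrac14m_2)\beta_2+m_3(\beta_2-\tfrac34\beta_3)\\
&\ge m_1\beta_2-Cm_3\|\Delta v\|^2 .
\end{align*}
Since $\langle\Delta v,v\rangle=\beta_2\dim V$, we obtain
$$
\|\Delta v\|^2\ge\lambda\langle\Delta v,v\rangle,\qquad\lambda=\frac{m_1}{(1+Cm_3)\dim V}.
$$
By (2), the $K$-invariant smooth vectors form a core for the restriction of $\bar\Delta$ to the $K$-invariant vectors. So the spectrum of this restriction lies in $\{0\}\cup[\lambda,\infty)$. Again by (2), its kernel consists of $G$-invariant vectors. The Main Theorem follows. \qed

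\subsection*{The Hamiltonian groups of $\CP^1$ and $\CP^2$}
The group $\Ham(\CP^1)$ does not have property (T). The reason is that points on a surface can wind around each other. This is the source of the representations in \cite{GMS} and of the quasimorphisms in \cite{GG}, and we use the same construction.

Let $\Omega$ be the space of ordered quadruples of distinct points of $\CP^1$, and let $\chi:\Omega\to\mathbb C\setminus\{0,1\}$ be the cross ratio. Given a Hamiltonian isotopy $g_s$ from the identity to $g$, let $\vartheta(g,x)$ be the total change of $\arg\chi(g_sx)$. It does not depend on the isotopy, because $\pi_1(\Ham(\CP^1))=\mathbb Z/2$ is finite. So $\vartheta$ is a continuous real cocycle, and
$$
(\pi_t(g)u)(x)=e^{it\vartheta(g^{-1},x)}u(g^{-1}x)
$$
defines continuous unitary representations on $L^2(\Omega)$. By dominated convergence, $\|\pi_t(g)1-1\|\to0$ as $t\to0$, uniformly for $g$ in any compact set. If $u$ is invariant under $\pi_t$, then each local branch of $e^{it\arg\chi}u$ is annihilated, as a distribution, by all Hamiltonian vector fields. These span the tangent spaces of $\Omega$, so each branch is constant. Continuing along a loop on which $\chi$ winds once around $0$, we get $u=0$ for $0<t<1$. Hence property (T) fails.

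For $\CP^2$ steps (1), (2) and (3) remain valid. But the thirteen forms used to define $\Lambda$ become linearly dependent, and the sign conditions in (5) fail for $N=3$. We do not know whether $\Ham(\CP^2)$ has property (T).

\end{document}
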